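\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\newtheorem{lettercorollary}[lettertheorem]{Corollary}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\nR}{\mathbb R}
\newcommand{\nS}{\mathbb S}
\newcommand{\R}{\mathrm R}
\newcommand{\V}{\mathcal V}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\title{Yamabe metrics in continuous conformal classes}
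\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the Yamabe problem on closed manifolds of every dimension $n\ge3$ for continuous Riemannian metrics whose scalar curvature is bounded below in the sense of Gromov. No derivative of the metric is assumed to exist. The main step is a $C^0$ version of the theorem of Aubin and Schoen: unless a continuous metric is conformal to the round sphere, the Yamabe constants of all uniformly nearby smooth metrics stay a definite amount below that of the sphere. The proofs rest on a transverse gauge for continuous conformal structures, in which the scalar curvature becomes an integrable function.
\end{abstract}

\tableofcontents

\section{Introduction}

A lower bound on scalar curvature survives when smooth metrics converge uniformly to a smooth limit. This theorem of Gromov \cite{Gr}, reproved with the Ricci flow by Bamler \cite{Ba}, gives meaning to such bounds for metrics without derivatives. We say that a continuous metric on a closed manifold has \emph{scalar curvature bounded below} if it is a uniform limit of smooth metrics $g_i$ with $\R_{g_i}\ge-\kappa$ for some constant $\kappa$. Burkhardt-Guim \cite{BG} characterized these metrics by a pointwise condition. They include the $C^0\cap W^{1,n}$ metrics with a distributional lower bound \cite{LLS}, and the analogous metrics on $\nR^3$ obey a positive mass theorem \cite{MY2}. We study the Yamabe problem in this class.

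\begin{question}\label{Q}
Let $g$ be a continuous metric with scalar curvature bounded below on a closed manifold of dimension $n\ge3$. Is there a metric of constant scalar curvature conformal to $g$?
\end{question}

Throughout, $M$ is a smooth closed connected manifold of dimension $n\ge3$, and $a_n=4\frac{n-1}{n-2}$, $2^*=\frac{2n}{n-2}$. For smooth $g$ put
\begin{equation}\label{energy}
E_g(u)=\int_M\bigl(a_n|\nabla u|_g^2+\R_gu^2\bigr)d\mu_g,\qquad
\lambda(M,g)=\inf_{u\ne0}\frac{E_g(u)}{\|u\|_{2^*}^2},\qquad \Lambda=\lambda(\nS^n).
\end{equation}
By the work of Yamabe \cite{Ya}, Trudinger \cite{Tr} and Aubin \cite{Au}, one has $\lambda(M,g)\le\Lambda$, and the infimum is attained if the inequality is strict. Aubin and Schoen \cite{Sc} proved that it is strict unless $(M,g)$ is conformally round; see \cite{LP}.

For rough metrics, Maxwell \cite{Max} treated the nonpositive case in $H^s$, $s>\frac n2$. Zhang \cite{Zh} obtained minimizers for $W^{1,p}$ metrics, $p>n$, assuming the strict inequality, and Madani \cite{Mad} proved that inequality for Sobolev metrics that are smooth near a point. Avalos, Cogo and Royo Abrego \cite{ACR1}, motivated by the $C^0$ theory of scalar curvature, solved the problem for $W^{2,q}$ metrics with $q>3$ on orientable three-manifolds. They later reached $q>2$ under a condition on the Cotton tensor \cite{ACR2}. Their work is our starting point. The closest result without derivative bounds is the theorem of Mazurowski and Yao \cite{MY1} on metrics on $\nS^3$ with almost maximal Yamabe constant, whose proof uses the Gauss--Bonnet theorem on level sets.

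Question~\ref{Q} presents two new obstacles. First, the scalar curvature of a continuous metric is not defined even as a distribution. One cannot simply take a limit of Yamabe metrics, because scalar curvature can jump up in a uniform limit \cite{Lo1,Wa}. Second, the proofs of the strict inequality use the Weyl tensor at a point or an expansion of the Green function, and neither is available.

\subsection{Main results}

We remove the first obstacle by a change of coordinates.

\begin{definition}\label{def:gauge}
A \emph{regular gauge} for a continuous metric $g$ on $M$ is a pair $(F,\gamma)$ with the following properties.
\begin{enumerate}
\item[(i)] $\gamma$ is a measurable metric with the volume form of a smooth metric $\bar g$, and $\gamma,\gamma^{-1}\in L^m$ for all $m<\infty$.
\item[(ii)] $F$ is a homeomorphism of $M$ with $F,F^{-1}\in W^{1,m}$ for all $m<\infty$, and $F^*\gamma=\rho^{\frac4{n-2}}g$ almost everywhere for a positive measurable function $\rho$.
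\item[(iii)] $\gamma^{-1}\in W^{1,1}$, $|\bar\nabla\gamma^{-1}|_\gamma\in L^2$ and $\bar\nabla_b\gamma^{ab}\in W^{1,2}$.
\end{enumerate}
\end{definition}

In a regular gauge the classical formula \eqref{scal} for the scalar curvature defines a function $\R_\gamma\in L^1(M)$. Hence \eqref{energy} defines $E_\gamma$ on Lipschitz functions, and with it $\lambda(M,\gamma)$. Our answer to Question~\ref{Q} is the following.

\begin{lettertheorem}\label{A}
Let $g$ be a continuous metric on $M$ with scalar curvature bounded below. Then $g$ has a regular gauge $(F,\gamma)$ in which $\lambda=\lambda(M,\gamma)$ is finite and is attained, in the sense that a normalized minimizing sequence converges in $L^{2^*}$. The limit $v$ is positive almost everywhere, $|\nabla\log v|_\gamma\in L^2$, and $v^{\frac4{n-2}}\gamma$ has constant scalar curvature $\lambda$:
\begin{equation}\label{csc}
\R_\gamma-a_n\bigl(\Delta_\gamma\log v+|\nabla\log v|_\gamma^2\bigr)=\lambda\,v^{\frac4{n-2}}
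\quad\text{in the sense of distributions.}
\end{equation}
Moreover $F^*(v^{\frac4{n-2}}\gamma)=u^{\frac4{n-2}}g$ with $u\in W^{1,2}(M)$. On every open set where $g$ is smooth, $u$ is smooth and positive, and $u^{\frac4{n-2}}g$ has scalar curvature $\lambda$ in the classical sense.
\end{lettertheorem}

One cannot expect $u$ to be bounded away from zero. Consider a rotationally symmetric conformal metric on $\nS^n$ that equals $(\log\frac1{|x|})^{\frac4{n-2}}dx^2$ near a point and is smooth elsewhere. It is continuous in geodesic polar coordinates, and replacing $|x|^2$ by $|x|^2+\varepsilon$ shows that its scalar curvature is bounded below. The conformal factors of the round metrics in its class all vanish at the point.

The next theorem removes the second obstacle. It needs no curvature hypothesis. We call a continuous metric $g$ \emph{conformally round} if there is a homeomorphism $\Phi:M\to\nS^n$ of class $W^{1,n}$ such that $\Phi^*g_{\nS^n}$ is a multiple of $g$ almost everywhere.

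\begin{lettertheorem}\label{B}
Let $g$ be a continuous metric on $M$ that is not conformally round. Then there is $\varepsilon>0$ such that $\lambda(M,g')\le\Lambda-\varepsilon$ for every smooth metric $g'$ with $\|g'-g\|_{C^0}<\varepsilon$.
\end{lettertheorem}

\begin{lettercorollary}\label{Cor}
Let $g$ be as in Theorem~\ref{B} and let $\kappa\ge0$. There are $\varepsilon,C>0$ with the following property. If $g'$ is smooth, $\|g'-g\|_{C^0}<\varepsilon$ and $\R_{g'}\ge-\kappa$, then every positive minimizer $u$ in \eqref{energy} for $g'$ with $\|u\|_{2^*}=1$ satisfies $\|u\|_{L^\infty}+\|u\|_{W^{1,2}}\le C$.
\end{lettercorollary}

Both theorems depend on the following construction.

\begin{lettertheorem}\label{D}
Let smooth metrics $g_i$ converge uniformly to a continuous metric $g$, and suppose that $\inf_i\lambda(M,g_i)>-\infty$. Then $g$ has a regular gauge $(F,\gamma)$ with $\lambda(M,\gamma)\ge\limsup_i\lambda(M,g_i)$. On every open set where $g$ is smooth, $F$ is a smooth diffeomorphism onto its image.
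\end{lettertheorem}

In particular $\lambda(M,\gamma)=\lambda(M,g)$ when $g$ is smooth. For general $g$ we do not claim that the gauge, or the number $\lambda(M,\gamma)$, is independent of the choices in its construction. The statements of Theorem~\ref{B} and Corollary~\ref{Cor} involve no such choices.

We briefly describe the method. The gauge condition is a version of Dirac's transverse gauge \cite{Di}; a different conformally invariant gauge, for H\"older metrics, is studied in \cite{JLS}. In Dirac's gauge the scalar curvature is a negative definite quadratic form in $\partial\gamma$ plus a null Lagrangian with variable coefficients. For continuous $g$ these coefficients can be unbounded, but they have small mean oscillation in a multiplicative sense. A commutator estimate in the spirit of Coifman, Rochberg and Weiss \cite{CRW} then shows that the negative term dominates.

To prove Theorem~\ref{B} we assume $\lambda(M,\gamma)\ge\Lambda$ and use one blow-up argument twice. At small scales it shows that $\gamma$ is H\"older continuous. At infinity in $M\setminus\{o\}$ it shows that the metric has finite Dirichlet energy, which is enough to define a mass. The argument combines the second variation of the Einstein--Hilbert action at the sphere, as in Brendle's test functions \cite{Br}, with a scaling argument like that of Simon \cite{Si}. The positive mass theorem is needed only for smooth metrics.

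\subsection{Outline of the paper}

Section~\ref{S2} collects formulas for the scalar curvature and facts about matrix functions of small mean oscillation. Section~\ref{S3} contains the commutator estimate and the blow-up analysis. In Section~\ref{S4} we construct the gauge and prove Theorem~\ref{D}. The remaining results are proved in Section~\ref{S5}.

\section{Preliminaries}\label{S2}

We write $I$ for the identity matrix and the Euclidean metric. We fix a smooth radial function $\chi:\nR^n\to[0,1]$ that equals $1$ on $B_1$ and is supported in $B_2$.

\subsection{Metrics with a fixed volume form}

Let $\gamma$ and $\bar g$ be smooth metrics with the same volume form. Put $S=\bar\nabla\gamma^{-1}$ and $Y^a=\bar\nabla_b\gamma^{ab}$. Let $S_{ikl}$ be the components of $S$ in a $\gamma$-orthonormal frame, with $l$ the index of differentiation. For any three-index array set
\[
(\tr S)_i=S_{ikk},\qquad \V(S)=-\tfrac14S_{ikl}S_{ikl}+\tfrac12S_{ikl}S_{ilk}.
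\]
The difference $C$ of the two Levi-Civita connections satisfies $C^k_{ik}=0$, $\gamma^{ij}C^k_{ij}=-Y^k$ and $\gamma^{ij}C^k_{il}C^l_{jk}=\V(S)$. The usual formula for the curvature in terms of $C$ therefore gives
\begin{equation}\label{scal}
\R_\gamma=-\bar\nabla_aY^a+\gamma^{ab}\overline{\Ric}_{ab}+\V(S).
\end{equation}
In a chart where the volume form is $dx$, the metric is \emph{unimodular}, meaning $\det\gamma=1$, and we may take $I$ as background. Then $S=\partial\gamma^{-1}$, $Y^a=\partial_b\gamma^{ab}$, and for $v$ supported in the chart
\begin{equation}\label{chart}
E_\gamma(v)=\int\bigl(a_n\gamma^{ab}\partial_av\,\partial_bv+Y^a\partial_a(v^2)+\V(S)v^2\bigr)dx .
\end{equation}
Passing from \eqref{scal} to \eqref{chart} uses only pointwise algebra, the Leibniz rule for $\bar\Gamma^a_{bc}\gamma^{bc}$, and one integration by parts. So \eqref{chart} also holds in a regular gauge. From now on, $S$ and $Y$ in a chart refer to the Euclidean background.

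\subsection{Continuous metrics with square-integrable derivatives}

For a continuous $W^{1,2}_{loc}$ metric $g$ and a smooth background $\bar g$, one integration by parts gives (see \cite{LL})
\begin{equation}\label{LLform}
E_g(v)=\int a_n|\nabla v|^2_g\,d\mu_g+\int\bigl(V^k\partial_k(v^2)+Zv^2\bigr)d\mu_{\bar g},
\qquad V^k=\frac{d\mu_g}{d\mu_{\bar g}}\bigl(g^{ik}C^j_{ji}-g^{ij}C^k_{ij}\bigr).
\end{equation}
Here $Z$ is a quadratic form in $\bar\nabla g$ plus a term linear in the curvature of $\bar g$, with coefficients depending smoothly on $g$. For unimodular $g$ and $\bar g=I$ this is \eqref{chart}.

For compactly supported $v$, the expression \eqref{LLform} is continuous in $(g,v)$ in the topology of $C^0\cap W^{1,2}$. By smooth approximation, $E_g$ obeys the usual transformation laws under conformal factors in $C^0\cap W^{1,2}_{loc}$ and diffeomorphisms in $C^1\cap W^{2,2}_{loc}$.

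\subsection{Matrix functions of small mean oscillation}

Let $d$ be the left-invariant Riemannian distance on $\GL^+(N)$ given by the Hilbert--Schmidt norm, and put $d(A)=d(A,I)$. Smooth homomorphisms are Lipschitz for $d$, we have $d(A,Ae)=d(e)$, and
\begin{equation}\label{dist}
|A^{\pm1}-I|\le Cd(A)e^{d(A)},\qquad d(A)\le C|A-I|+Cd(A)^2 .
\end{equation}
Let $A:\Omega\to\GL^+(N)$ be measurable. For a ball $B\subset\Omega$, let $A_B$ minimize $P\mapsto\fint_Bd(A,P)$ and let $\osc_BA$ be the minimum. Put $[A]_\Omega=\sup_{B\subset\Omega}\osc_BA$. We call $A$ \emph{$\eta$-tame} if $[A]_\Omega\le\eta$. Below, $\Omega$ is a ball, a cube or $\nR^n$.

We fix a large exponent $p$ and a small $\delta>0$, both depending only on $n$, and we take $\eta$ small in terms of them. In an exponent, $C\delta$ denotes a dimensional multiple of $\delta$.

For $\eta$-tame $A$, the John--Nirenberg inequality applied to $d(A,A_B)$ gives
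\[
\fint_B\exp\bigl(c\,d(A,A_B)/\eta\bigr)\le C.
\]
Also, doubling $B$ moves $A_B$ by at most $C\eta$. So if one of the balls $B,B'\subset\Omega$ contains the other, and $t\ge1$ is the ratio of their radii, then
\begin{equation}\label{JN}
\Bigl(\fint_B\bigl|(A_{B'}^{-1}A)^{\pm1}-I\bigr|^p\Bigr)^{1/p}\le C\eta\,t^\delta .
\end{equation}

Suppose now that $A=DF$. Morrey's inequality gives $|A_B^{-1}(F(y)-F(z))-(y-z)|\le C\eta r$ on $B=B_r(z)$. If $A_{B_1(z)}$ lies in a fixed compact set and $r=|y-z|$, it follows that
\begin{equation}\label{distortion}
c\min\{r^{1-\delta},r^{1+\delta}\}\le|F(y)-F(z)|\le C\max\{r^{1-\delta},r^{1+\delta}\}.
\end{equation}
If $F$ is injective, then $F(B_r(z))$ contains the ball about $F(z)$ whose radius is the left side of \eqref{distortion}.

\section{Analytical results}\label{S3}

\subsection{A commutator estimate}

Let $\Pi=\nabla\Delta^{-1}\dv$ act on the last index of functions $\nR^n\to\nR^N\otimes\nR^n$. Matrices in $\GL^+(N)$ act on the first factor. The proof of the next lemma follows Str\"omberg's argument for commutators, recorded in \cite{Ja}.

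\begin{lemma}\label{comm}
Let $H:\nR^n\to\GL^+(N)$ be periodic and $\eta$-tame, and let $\mathcal C_H=H^{-1}\Pi H-\Pi$. Then $\|\mathcal C_H\varphi\|_2\le C\eta\|\varphi\|_2$ for every compactly supported $\varphi\in L^2$.
\end{lemma}

\begin{proof}
First let $\varphi$ be bounded and put $w=H^{-1}\Pi H\varphi$. Then $w\in L^2$, because $\Pi H\varphi$ lies in $L^p$ and is $O(|y|^{-n})$. Fix a ball $B$ and put $G=H_B^{-1}H$. Constant matrices commute with $\Pi$, so
\[
\mathcal C_H\varphi=(I-G)w+\Pi\bigl((G-I)\varphi\bigr).
\]
Let $\mathcal M\varphi$ be the maximal function formed with $L^{3/2}$ averages, evaluated at any point of $B$. By \eqref{JN}, the modulus of the first term has mean at most $C\eta\,\mathcal Mw$ on $B$. Split $(G-I)\varphi$ into its parts inside and outside $2B$. The inner part contributes at most $C\eta\,\mathcal M\varphi$, since $\Pi$ is bounded on $L^{5/4}$. By the kernel estimate, the outer part contributes a function whose oscillation on $B$ is at most $C\sum_k2^{-k}\eta2^{k\delta}\mathcal M\varphi$.

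The Fefferman--Stein inequality now gives
\[
\|\mathcal C_H\varphi\|_2\le C\eta(\|w\|_2+\|\varphi\|_2)\le C\eta(\|\mathcal C_H\varphi\|_2+2\|\varphi\|_2),
\]
and we absorb the first term. The general case follows by truncation, since $\Pi$ is bounded on $L^{3/2}$.
\end{proof}

A tame function on a cube extends by even reflections to a periodic function on $\nR^n$, with $\eta$ replaced by $C\eta$. We always use this extension.

\subsection{Coercivity and semicontinuity}

Let $\gamma$ be a measurable unimodular metric on an open subset of $\nR^n$, with $\gamma^{-1}\in W^{1,1}_{loc}$ and $|S|_\gamma\in L^2_{loc}$. A \emph{tame parametrization} of $\gamma$ over a ball $\Omega$ is a pair $(F,e)$ with the following properties. The map $F\in W^{1,p}(\Omega)$ is a homeomorphism onto an open subset of the domain of $\gamma$, and $DF$ is $\eta$-tame. The function $e:\Omega\to\SL(n)$ satisfies $|e-I|\le\eta$. Finally,
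\[
\gamma^{-1}\circ F=\Theta\Theta^T,\qquad\text{where }\Theta=J^{-1/n}(DF)\,e,\quad J=\det DF .
\]
We write $y$ for points of $\Omega$ and $x=F(y)$. Since $p$ is large and $(DF)^{\pm1}\in L^p$, the change of variables formula holds, and so does the chain rule for $\gamma^{-1}\in W^{1,3/2}_{loc}$.

The columns of $\Theta$ form a $\gamma$-orthonormal frame. Let $\sigma$ be $J^{1/2}$ times the array of components of $S\circ F$ in this frame. Then
\[
|S|^2_\gamma\,dx=|\sigma|^2dy,\qquad \V(S)\,dx=\V(\sigma)\,dy,\qquad |Y|_\gamma^2\,dx=|\tr\sigma|^2dy,
\]
and the chain rule gives
\begin{equation}\label{sigma}
\sigma=\bigl(H^{-1}\partial_y(\gamma^{-1}\circ F)\bigr)e,\qquad H=J^{\frac1n-\frac12}\,\Theta\otimes\Theta .
\end{equation}
Here $H$ acts on the first two indices and $e$ on the last one. The function $H$ is $C\eta$-tame.

If $\tau=\Pi\tau$, then $\int\tau_{ikl}\tau_{ilk}=\int|\tr\tau|^2$ by Plancherel's theorem. Hence every $\tau\in L^2$ satisfies
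\begin{equation}\label{null}
\int\V(\tau)\le-\tfrac14\|\tau\|_2^2+\tfrac12\|\tr\tau\|_2^2+C\|\tau\|_2\|(1-\Pi)\tau\|_2 .
\end{equation}

\begin{lemma}\label{garding}
Let $v$ be Lipschitz, with $v\circ F$ supported in the interior of a cube contained in $\Omega$. Then
\[
E_\gamma(v)\le-\frac18\int|S|_\gamma^2v^2\,dx+C\int\bigl(|\nabla v|^2_\gamma+|Y|^2_\gamma v^2\bigr)dx .
\]
\end{lemma}

\begin{proof}
Put $\zeta=v\circ F$, $\tau=\zeta\sigma$ and
\[
\varphi=H^{-1}\partial_y(\zeta\,\gamma^{-1}\circ F)=\tau e^{-1}+J^{\frac12-\frac1n}I\otimes\partial_y\zeta .
\]
The square of the $L^2$ norm of the last term is at most $C\int|\nabla v|_\gamma^2dx$. Since $H\varphi$ is a gradient, $(1-\Pi)\varphi=\mathcal C_H\varphi$. Lemma~\ref{comm} gives
\[
\|(1-\Pi)\tau\|_2\le C\eta\|\tau\|_2+C\bigl\||\nabla v|_\gamma\bigr\|_2 .
\]
Now use \eqref{null} in \eqref{chart}.
\end{proof}

Fix $s=\frac{2n}{n+1}$ and $q=\frac{2n-1}{n-1}$. Then $s<2<q$, and $W^{1,s}$ embeds compactly in $L^q$ on cubes and balls.

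\begin{lemma}\label{usc}
On a cube $Q$, let $H_j$ be $C\eta$-tame with $H_j^{\pm1}\to H^{\pm1}$ in $L^p$. Let $|e_j-I|\le\eta$ and $e_j\to e$ in measure. Let $f_j\in W^{1,1}(Q)$ be matrix functions bounded in $L^1$. Suppose that $\sigma_j=(H_j^{-1}\partial f_j)e_j$ is bounded in $L^2$ and that $\tr\sigma_j$ converges in $L^2$.

Then, along a subsequence, $f_j\to f$ in $L^q$ and $\sigma_j\rightharpoonup\sigma=(H^{-1}\partial f)e$ in $L^2$. If continuous functions $\zeta_j$, supported in a fixed compact subset of the interior of $Q$, converge uniformly to $\zeta$, then
\[
\limsup_j\int\zeta_j^2\Bigl(\V(\sigma_j)+\tfrac18|\sigma_j-\sigma|^2\Bigr)\le\int\zeta^2\,\V(\sigma).
\]
\end{lemma}

\begin{proof}
The derivative $\partial f_j=H_j\sigma_je_j^{-1}$ is bounded in $L^s$. This gives the convergence statements, and also $H_j^{-1}f_j\to H^{-1}f$ in $L^2$.

By uniform approximation we may assume that $\zeta_j=\zeta$ is smooth. Put $\tau_j=\zeta(\sigma_j-\sigma)$, $\varphi_j=H_j^{-1}\partial(\zeta f_j)$ and $\varphi=H^{-1}\partial(\zeta f)$. Then $\varphi_j-\varphi=\tau_je_j^{-1}+o(1)$ in $L^2$, and
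\[
(1-\Pi)(\varphi_j-\varphi)=\mathcal C_{H_j}(\varphi_j-\varphi)+(\mathcal C_{H_j}-\mathcal C_H)\varphi .
\]
The last term tends to zero in $L^2$. This is clear for bounded $\varphi$, and it follows in general because the operators are uniformly bounded. Hence $\|(1-\Pi)\tau_j\|_2\le C\eta\|\tau_j\|_2+o(1)$.

Since $\tr\tau_j\to0$ in $L^2$, \eqref{null} gives $\int\V(\tau_j)\le-\frac18\|\tau_j\|_2^2+o(1)$. Finally $\int\zeta^2\V(\sigma_j)=\int\zeta^2\V(\sigma)+\int\V(\tau_j)+o(1)$ by weak convergence.
\end{proof}

\subsection{Blow-up analysis}

Let $U=(1+|x|^2)^{-\frac{n-2}2}$, so that $a_n\int|\partial U|^2=\Lambda\|U\|_{2^*}^2$. Put
\[
\mathcal T(v,w)=\tfrac{a_n}2(\partial v\otimes\partial w+\partial w\otimes\partial v)-\partial^2(vw).
\]
With $k=\gamma^{-1}-I$, formula \eqref{chart} becomes
\begin{equation}\label{expand}
E_\gamma(v)=\int\bigl(a_n|\partial v|^2+k\cdot\mathcal T(v,v)+\V(S)v^2\bigr)dx .
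\end{equation}
A direct computation gives
\[
\mathcal T(U,U)=\Psi I,\qquad\Psi=2(n-2)(1+|x|^2)^{1-n},
\]
and $\det(I+k)=1$ implies
\begin{equation}\label{trace}
\bigl|\tr k-\tfrac12|k|^2\bigr|\le C|k|^2\min\{|k|,1\}.
\end{equation}
For $\psi\in C_c^\infty(\nR^n)$, let $\mathcal Q_0(\psi)$ be the coefficient of $t^2$ in $a_n\int|\partial(U+t\psi)|^2-\Lambda\|U+t\psi\|^2_{2^*}$. For a symmetric matrix function $h$ set
\[
\mathcal Q(h,\psi)=\mathcal Q_0(\psi)+\int\Bigl(2h\cdot\mathcal T(U,\psi)+\tfrac12\Psi|h|^2+U^2\V(\partial h)\Bigr)dx .
\]
We also write $\LL=\Delta+(1-\frac2n)\nabla\dv$, acting on vector fields.

\begin{lemma}\label{linear}
Let $h\in W^{1,2}_{loc}(\nR^n)$ be symmetric, trace-free and divergence-free, with
\[
\int_{B_t}\bigl(|\partial h|^2+t^{-2}|h|^2\bigr)\le Ct^{\,n-2+\frac12}\quad\text{for }t\ge1.
\]
Then $\inf_\psi\mathcal Q(h,\psi)\le0$, and the infimum is negative unless $h$ is constant.
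\end{lemma}

\begin{proof}
The round metric $g_0=U^{\frac4{n-2}}I$ is a critical point of $\mathcal S(g)=\int\R_g\,d\mu_g-\Lambda\operatorname{vol}(g)^{2/2^*}$ on $\nS^n$. Suppose for a moment that $h$ is any smooth trace-free field with compact support, and let $\gamma_t^{-1}=e^{th}$. By \eqref{expand}, $\mathcal Q(h,\psi)$ is the coefficient of $t^2$ in $\mathcal S\bigl((U+t\psi)^{\frac4{n-2}}\gamma_t\bigr)$. Thus
\begin{equation}\label{hessian}
\mathcal Q(h,\psi)=\tfrac12\mathcal S''(\dot g,\dot g),\qquad\dot g=-U^{\frac4{n-2}}h+\frac4{n-2}\frac\psi U\,g_0 .
\end{equation}
The norm $\bigl(\int U^2(|\partial h|^2+(1+|x|^2)^{-1}|h|^2)\bigr)^{1/2}$ controls the $W^{1,2}(\nS^n)$ norm of $U^{\frac4{n-2}}h$, and both sides of \eqref{hessian} are continuous for it. The field $h$ of the lemma has finite norm, because $n\ge3$. So \eqref{hessian} holds for it by cutting off and mollifying.

On the sphere, write $-U^{\frac4{n-2}}h=h^{TT}+\mathsf L_Xg_0+fg_0$, where $h^{TT}\in W^{1,2}$ is transverse and trace-free, $X\in W^{2,2}$ and $f\in W^{1,2}$. Since $C_c^\infty(\nR^n)$ is dense in $W^{1,2}(\nS^n)$, we can let $\frac4{n-2}\psi/U$ tend to $-f$. Then $\mathcal Q(h,\psi)$ tends to $\frac12\mathcal S''(h^{TT},h^{TT})$, by diffeomorphism invariance. By \cite[Theorem 4.60]{Be}, this is a negative multiple of $\int(|\nabla h^{TT}|^2+2K_0|h^{TT}|^2)$, where $K_0>0$ is the curvature of $g_0$.

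If $h^{TT}=0$, then $-h$ is the trace-free part of $\partial X+\partial X^T$, and $\dv h=0$ reads $\LL X=0$. Hence $\Delta\dv X=0$ and $\Delta^2h=0$. As $h$ has sublinear growth, it is constant.
\end{proof}

\begin{proposition}\label{blowup}
Let $T_j\to\infty$ and $\omega_j>0$. Let $\gamma_j$ have tame parametrizations $(F_j,e_j)$ over $B_{T_j}$ with $F_j(0)=0$, and let $DF_j\to I$ and $e_j\to I$ in measure on bounded sets. Assume:
\begin{enumerate}
\item[(i)] $\omega_j^2\ge T_j^{-1/3}$, and $\int_{B_t}|\sigma_j|^2\le\omega_j^2\,t^{\,n-2+\frac14}$ for $1\le t\le T_j$;
\item[(ii)] $\omega_j^{-1}\tr\sigma_j\to0$ in $L^2_{loc}$;
\item[(iii)] $E_{\gamma_j}(v_j)\ge\Lambda\|v_j\|^2_{2^*}-o(\omega_j^2)$ for every sequence $v_j\in C_c^\infty(F_j(B_{T_j}))$ that is bounded in $C^1$.
\end{enumerate}
Then $\int_{B_1}|\sigma_j|^2=o(\omega_j^2)$.
\end{proposition}

\begin{proof}
It suffices to prove this along a subsequence.

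\emph{Step 1: The linear limit.} By tameness, $(DF_j)^{\pm1}$ and $H_j^{\pm1}$ tend to $I$ in $L^p_{loc}$, and $F_j$ tends to the identity locally uniformly. Compose $F_j$ with matrices in $\SL(n)$ tending to $I$, and push $\gamma_j$ forward accordingly, so that the mean of $\gamma_j^{-1}\circ F_j$ over $B_1$ is a multiple $c_jI$. This affects neither $\sigma_j$ nor the hypotheses.

Put $k_j=\gamma_j^{-1}-I$ and $f_j=\omega_j^{-1}k_j\circ F_j$. By \eqref{sigma}, \eqref{JN} and (i),
\[
\Bigl(\fint_{B_t}|\partial f_j|^s\Bigr)^{1/s}\le Ct^{-1+\frac18+C\delta}\qquad(1\le t\le T_j).
\]
Since $\det\gamma_j=1$, we have $|c_j-1|\le|\gamma_j^{-1}-c_jI|$ pointwise. The Sobolev--Poincar\'e inequality, used first on $B_1$ and then on dyadic balls, gives
\begin{equation}\label{growth}
\Bigl(\fint_{B_t}|f_j|^q\Bigr)^{1/q}\le Ct^{\frac18+C\delta}\qquad(1\le t\le T_j).
\end{equation}
By Lemma~\ref{usc} we may assume that $f_j\to h$ in $L^q_{loc}$ and $\omega_j^{-1}\sigma_j\rightharpoonup\partial h$ in $L^2_{loc}$. By (ii), $\dv h=0$. Since $k_j\circ F_j\to0$ in measure on bounded sets, \eqref{trace} gives
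\begin{equation}\label{tracelimit}
\omega_j^{-2}(\tr k_j\circ F_j)\,J_j\to\tfrac12|h|^2\quad\text{in }L^1_{loc}.
\end{equation}
We may assume that either $\omega_j\to0$ or $\inf\omega_j>0$. In the first case $\tr h=0$ by \eqref{tracelimit}, so $h$ satisfies the hypotheses of Lemma~\ref{linear}. In the second case $h=0$.

\emph{Step 2: Test functions.} Fix $\psi\in C_c^\infty(\nR^n)$, with $\psi=0$ in the second case. Put $L_j=T_j^{1/2}$ and
\[
v_j(x)=\chi(x/L_j)U(x)+\omega_j\psi(x).
\]
By \eqref{distortion}, $v_j$ is admissible in (iii). By (i), $L_j^{2-n+C\delta}=o(\omega_j^2)$. We treat the three terms of \eqref{expand} in turn. For the first,
\[
a_n\int|\partial v_j|^2-\Lambda\|v_j\|_{2^*}^2=\omega_j^2\mathcal Q_0(\psi)+O(L_j^{2-n})+o(\omega_j^2).
\]

For the second, $|\mathcal T(v_j,v_j)|\le CL_j^{2-2n}$ on $L_j\le|x|\le2L_j$, while $\int_{B_{2L_j}}|k_j|\,dx\le CL_j^{n+C\delta}$ by \eqref{JN} and \eqref{distortion}. Also $k_j\to0$ in $L^1_{loc}$. Hence
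\[
\int k_j\cdot\mathcal T(v_j,v_j)=\int_{B_{L_j}}\Psi\tr k_j+2\omega_j\int k_j\cdot\mathcal T(U,\psi)+o(\omega_j^2).
\]
Now change variables to $y$. By (i), \eqref{growth}, \eqref{trace} and \eqref{distortion}, a shell $t\le|y|\le2t$ contributes at most $C\omega_j^2\,t^{\,2-n+\frac14+C\delta}$ to each of $\int\Psi|\tr k_j|$ and $\int|\V(S_j)|v_j^2$. The exponent is negative. After division by $\omega_j^2$, the region outside a large ball is therefore uniformly negligible.

On that large ball we use \eqref{tracelimit} for the second term. For the third term we use Lemma~\ref{usc}, with $\zeta_j$ equal to $v_j\circ F_j$ times a fixed cutoff. Together with (iii), this yields
\[
0\le\mathcal Q(h,\psi)-\frac18\limsup_j\int_{B_1}U^2\bigl|\omega_j^{-1}\sigma_j-\partial h\bigr|^2 .
\]
In the first case $\psi$ is arbitrary, so Lemma~\ref{linear} shows that $h$ is constant and that the upper limit vanishes. In the second case $\mathcal Q(0,0)=0$ gives the same conclusion.
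\end{proof}

\section{The regular gauge}\label{S4}

Fix a continuous metric $g$ on $M$. We will choose a large constant $K$ and small constants $\varepsilon\le\eta$, all depending only on $n$. The constants $C$ in Proposition~\ref{gauge} and in the a priori estimates of its proof do not depend on them.

Choose a smooth metric $\bar g$ with $|g-\bar g|_{\bar g}\le\varepsilon/2$, and multiply $g$ and $\bar g$ by a large constant. Then there are finitely many charts onto $B_{2K}$, whose unit balls cover $M$, in which $\det\bar g=1$ and $\|\bar g-I\|_{C^3}\le\varepsilon$. They are obtained by modifying one normal coordinate. We call them \emph{standard charts}, and use each both in the source, with variable $y$, and in the target, with variable $x$.

Let $g'$ be smooth with $|g'-\bar g|_{\bar g}\le\varepsilon$. For a diffeomorphism $F$ that is uniformly close to the identity, let $\gamma$ be the metric conformal to $F_*g'$ with the volume form of $\bar g$. Our gauge condition is
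\begin{equation}\label{dirac}
\bar\nabla_b\gamma^{ab}=X^a,\qquad X(x)=-\exp_x^{-1}\bigl(F^{-1}(x)\bigr),
\end{equation}
where $\exp$ is the exponential map of $\bar g$. The right side serves to remove the kernel of the linearized operator.

In a standard chart put $\hat g=(\det g')^{-1/n}g'$. Then $\gamma^{-1}\circ F=J^{-2/n}DF\,\hat g^{-1}DF^T$. By the Piola identity, \eqref{dirac} becomes
\begin{equation}\label{system}
\partial_k\bigl(J^{1-\frac2n}\hat g^{kl}\partial_lF^a\bigr)=JX^a-J^{1-\frac2n}\hat g^{kl}\,\bar\Gamma^a_{bc}(F)\,\partial_kF^b\partial_lF^c,
\end{equation}
with $X=F-y+O(\varepsilon|F-y|)$. This system makes sense for local diffeomorphisms as well. The key point is that its left side is covariant under \emph{all} orientation-preserving affine maps of the target.

Let $\mathcal N(F)$ be the supremum, over the standard charts, of the following three quantities:
\begin{itemize}
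\item $|F(y)-y|$ for $y\in B_K$;
\item $\fint_Bd(DF)$ for unit balls $B\subset B_K$;
\item $\osc_BDF$ for balls $B\subset B_K$ of radius at most $1$.
\end{itemize}
If $\mathcal N(F)\le\eta$, then $DF$ is $C\eta$-tame on $B_K$. Let $m(z,r)=\sup_{y,y'\in B_r(z)}|\hat g(y)-\hat g(y')|$, so that $m\le C\varepsilon$.

\subsection{Solving the gauge equation}

\begin{proposition}\label{gauge}
For every such $g'$ there is a smooth diffeomorphism $F$ solving \eqref{dirac} with $\mathcal N(F)\le\eta$. Moreover, for some $\vartheta=\vartheta(n)\in(0,\frac14)$,
\begin{equation}\label{vmo}
[DF]_{B_r(z)}\le C\bigl(\eta r^\vartheta+m(z,\sqrt r)\bigr)\qquad(z\in B_{K-1},\ r\le1).
\end{equation}
\end{proposition}

\begin{proof}
In Steps 1 and 2, $F$ is a $C^2$ solution of \eqref{system} with $\mathcal N(F)\le\eta$, and $A=DF$.

\emph{Step 1: Small scales.} Let $r\le\frac12$ and $\Phi=[A]_{B_{2r}(z)}$. Take a ball $B=B_t(z')\subset B_{2r}(z)$, and define $\xi$ on $B_1$ by
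\[
y+\xi(y)=t^{-1}A_B^{-1}F(z'+ty).
\]
This map solves \eqref{system} with the right side multiplied by $t(\det A_B)^{\frac2n-1}A_B^{-1}$. By \eqref{JN}, the new right side has $L^2(B_1)$ norm at most $C\eta t^{1-C\delta}\le C\eta r^{1/2}$.

Freeze $\hat g$ at $z'$ and expand the left side at the identity. The quadratic remainder is bounded by $Cd^2e^{Cd}$, where $d=d(I+D\xi)$. The John--Nirenberg inequality therefore gives $\|D\xi\|_2\le C\Phi$ and
\[
\LL_0\xi=\dv f_1+f_0,\qquad\|f_0\|_2+\|f_1\|_2\le Cb,\qquad b=\Phi^2+m(z,2r)+\eta r^{1/2}.
\]
Here $\LL_0$ has constant coefficients close to those of $\LL$, so it is strongly elliptic.

Write $\xi=\xi_1+\xi_2$ with $\LL_0\xi_1=0$ and $\xi_2\in W^{1,2}_0(B_1)$. Then $\|D\xi_2\|_2\le Cb$. Put $P=I+D\xi_1(0)$. Interior estimates give $|P-I|\le C(\Phi+b)$ and, for $\theta<\frac14$,
\[
\fint_{B_\theta}|I+D\xi-P|\le C\theta\Phi+C_\theta b .
\]
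By the second inequality in \eqref{dist}, the same bound holds for $\fint_{B_\theta}d(I+D\xi,P)$. Every ball in $B_{\theta r}(z)$ has the form $B_{\theta t}(z')$ with $B_t(z')\subset B_{2r}(z)$. So $[A]_{B_{\theta r}(z)}\le C\theta\Phi+C_\theta b$. Fixing $\theta$ small and then taking $\eta$ small, we obtain
\[
[A]_{B_{\theta r}(z)}\le\tfrac12[A]_{B_{2r}(z)}+C\bigl(m(z,2r)+\eta r^{1/2}\bigr).
\]
Iterating from radius $\sqrt r$ down to radius $r$ proves \eqref{vmo}.

\emph{Step 2: Improvement to $\mathcal N(F)\le\eta/2$.} Now let $\xi=F-y$. Equation \eqref{system} reads $-\LL\xi+\xi=\dv f_1+f_0$. On each unit ball $B\subset B_K$ we have $\|f_i\|_{L^2(B)}\le C(\varepsilon+\eta^2)$ and $\|\xi\|_{W^{1,2}(B)}\le C\eta$. Test the equation with $w^2\xi$, where $w=(e^{-c|y|}-e^{-c(K-1)})_+$ and $c$ is small. This gives
\begin{equation}\label{unit}
\|\xi\|_{W^{1,2}(B_{10})}\le C\sup_B\bigl(\|f_0\|_{L^2(B)}+\|f_1\|_{L^2(B)}\bigr)+Ce^{-cK/2}\sup_B\|\xi\|_{W^{1,2}(B)} .
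\end{equation}
The right side is at most $C\beta\eta$, where $\beta=\varepsilon/\eta+\eta+e^{-cK/2}$.

By \eqref{dist}, $\fint_{B_{10}}d(A)\le C\beta\eta$. Interpolation with the bound $\|\xi\|_{W^{1,p}(B_{10})}\le C\eta$ gives $\sup_{B_{10}}|\xi|\le C\beta^c\eta$. For a ball in $B_{10}$ of radius at least $r_1$, the oscillation of $A$ is at most $Cr_1^{-n}\beta\eta$. For smaller balls it is at most $C(\eta r_1^\vartheta+\varepsilon)$ by \eqref{vmo}. Given $\nu>0$, choose $r_1$ small, then $K$ large, then $\eta$ and $\varepsilon/\eta$ small. All these quantities are then at most $\nu\eta$ on $B_{10}$, in every standard chart.

It remains to change charts. A transition map has differential within $C\varepsilon$ of $O(n)$ and second derivatives bounded by $C\varepsilon$. Conjugation by $O(n)$ preserves $d$, and a right factor $I+O(\varepsilon)$ moves $A$ by at most $C\varepsilon$. For the left factor $G$, which is the differential of the transition map evaluated at $F(y)$, use
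\[
d(GA,G_0A)\le C|G-G_0||A||A^{-1}|,
\]
where $G_0$ is its value at the center of the ball. On a ball of radius $r$ the mean of the right side is at most $C\varepsilon r^{1-C\delta}$, by \eqref{JN} and \eqref{distortion}. Since the unit balls of the charts cover $M$, we get $\mathcal N(F)\le C\nu\eta+C\varepsilon\le\eta/2$ for suitable $\nu$.

\emph{Step 3: Existence.} Let $\mathcal U$ be the open set of $C^{2,\vartheta}$ vector fields on $M$ whose exponential $F$ has $\det DF>0$ and $\mathcal N(F)<\eta$. Consider \eqref{system} for the metrics $(1-t)\bar g+tg'$, $0\le t\le1$. After parallel transport from $F(y)$ to $y$, it defines a smooth map from $[0,1]\times\mathcal U$ to the $C^{0,\vartheta}$ vector fields.

By affine covariance, the principal symbol of the linearization at any point is conjugate to a positive multiple of that of $\LL_0$. Its eigenvalues are real, nonzero and of one sign. The linearization is therefore elliptic, and it is Fredholm of index zero.

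By \eqref{vmo} and Campanato's criterion, solutions are bounded in $C^{1,\vartheta}$, with $DF$ in a compact subset of $\GL^+(n)$. These bounds depend on $g'$. Schauder estimates then bound all derivatives. With Step 2, this shows that the set of solutions is compact in $[0,1]\times\mathcal U$.

At $t=0$ the identity is a solution. For any solution at $t=0$ we have $m(z,r)\le C\varepsilon r$, so \eqref{vmo} gives $|D\xi|\le C\eta$. Subtracting the equation of the identity, we may take $|f_i|\le C\eta(|\xi|+|D\xi|)$ in Step 2. Taking the maximum of \eqref{unit} over the standard charts then forces $\xi=0$. The same argument shows that the linearization at the identity is injective.

Thus the mod $2$ degree \cite{Sm} equals one, and there is a solution at $t=1$. It is a local diffeomorphism of $M$ homotopic to the identity, hence a diffeomorphism.
\end{proof}

\subsection{Passing to the limit}

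\begin{proof}[Proof of Theorem~\ref{D}]
Pass to a subsequence along which $\lambda(M,g_i)$ tends to its upper limit. For large $i$, let $(F_i,\gamma_i)$ be given by Proposition~\ref{gauge} with $g'=g_i$. In a standard chart, $(F_i,\hat g_i^{-1/2})$ is a tame parametrization of $\gamma_i$, with $C\eta$ in place of $\eta$.

The $g_i$ are equicontinuous. By \eqref{vmo}, $[DF_i]_{B_r(z)}\to0$ as $r\to0$, uniformly in $i$ and $z$. The John--Nirenberg inequality on small balls then bounds $(DF_i)^{\pm1}$ in every $L^m$, $m<\infty$. Moreover, $DF_i$ is uniformly close in mean to a bounded function that is constant on the cells of a fine grid, so the sequence is precompact in measure.

Along a subsequence, therefore, $F_i\to F$ in every $W^{1,m}$ and $(DF_i)^{-1}\to(DF)^{-1}$ in every $L^m$. The inverses $F_i^{-1}$ are bounded in every $W^{1,m}$. So $F$ is a homeomorphism with the regularity in Definition~\ref{def:gauge}(ii). It satisfies \eqref{system} weakly, and it satisfies \eqref{vmo}, with $g'=g$.

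Define $\gamma$ from $F$ and $g$ as before. By change of variables, $\gamma_i^{\pm1}\to\gamma^{\pm1}$ in every $L^m$, and $\gamma$ satisfies \eqref{dirac}. In particular $\bar\nabla_b\gamma^{ab}\in W^{1,2}$. In a standard chart, $Y_i^a=X_i^a-\bar\Gamma^a_{bc}\gamma_i^{bc}$, so $Y_i$ and $\tr\sigma_i$ converge in every $L^m$.

For $v=\chi$ in a standard chart we have $E_{\gamma_i}(v)\ge\lambda(M,g_i)\|v\|_{2^*}^2\ge-C$. Lemma~\ref{garding} then bounds $|\bar\nabla\gamma_i^{-1}|_{\gamma_i}$ in $L^2(M)$. Hence $\gamma^{-1}\in W^{1,3/2}$, and Lemma~\ref{usc} applies to $f_i=\gamma_i^{-1}\circ F_i$. It shows that $|\bar\nabla\gamma^{-1}|_\gamma\in L^2$, so $(F,\gamma)$ is a regular gauge.

Let $v$ be Lipschitz on $M$, and let $\sum_\alpha\chi_\alpha^2=1$ be a partition of unity subordinate to the unit balls of the charts. Write $\int\R_{\gamma_i}(\chi_\alpha v)^2$ as in \eqref{chart}, and apply Lemma~\ref{usc} with $\zeta_i=(\chi_\alpha v)\circ F_i$. This gives
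\begin{equation}\label{limsup}
E_\gamma(v)\ge\limsup_iE_{\gamma_i}(v)=\limsup_iE_{g_i}(\rho_i\,v\circ F_i),
\end{equation}
where $F_i^*\gamma_i=\rho_i^{\frac4{n-2}}g_i$ and $\rho_i\to\rho$ in every $L^m$. All the $\gamma_i$ have the same volume form, so $\lambda(M,\gamma)\ge\lim\lambda(M,g_i)$.

Where $g$ is smooth, \eqref{vmo} shows that $DF$ is H\"older continuous and invertible. After an affine normalization on a small ball, \eqref{system} is a strongly elliptic system in divergence form. So $F$ is smooth there, by difference quotients and Schauder theory \cite{Gi}.
\end{proof}

\section{The Yamabe problem}\label{S5}

Fix $0<\alpha\le\frac1{16}$. A continuous function or Riemannian metric is \emph{of Morrey class} if it lies in $W^{1,2}_{loc}$ and locally satisfies $\int_{B_r}|\partial(\cdot)|^2\le Cr^{n-2+2\alpha}$. It is then of class $C^{0,\alpha}$.

\subsection{Regularity in the extremal case}

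\begin{proposition}\label{holder}
Let $(F,\gamma)$ be the gauge constructed in Section~\ref{S4}. If $\lambda(M,\gamma)\ge\Lambda$, then $\gamma$ is a continuous metric of Morrey class.
\end{proposition}

\begin{proof}
In a standard chart put $\mathcal A(z,r)=\int_{B_r(z)}|\sigma|^2dy$. We claim that
\begin{equation}\label{decay}
\mathcal A(z,r)\le Cr^{\,n-2+\frac14}\qquad(z\in B_2,\ r\le1).
\end{equation}
Suppose not, and take $z_j\to z$ and $s_j\le1$ with $\mathcal A(z_j,s_j)s_j^{-(n-2+1/4)}\to\infty$. A linear change of the variable $y$ lets us assume that $\hat g(z)=I$. Let $r_j$ maximize $\mathcal A(z_j,r)r^{-(n-2+1/4)}$ over $[s_j,1]$. Then $r_j\to0$. Put $P_j=(DF)_{B_{r_j}(z_j)}$, $T_j=1/r_j$ and
\[
F_j(y)=r_j^{-1}P_j^{-1}\bigl(F(z_j+r_jy)-F(z_j)\bigr),\qquad e_j(y)=\hat g^{-1/2}(z_j+r_jy).
\]
By \eqref{vmo} and the continuity of $g$, we have $DF_j\to I$ and $e_j\to I$ in measure on bounded sets.

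Let $\gamma_j$ be $\ell_j^{-2}\gamma$ written in the new target coordinates, where $\ell_j=r_j(\det P_j)^{1/n}$. It is unimodular and is parametrized by $(F_j,e_j)$. Moreover
\[
\int_{B_t}|\sigma_j|^2=\ell_j^{2-n}\mathcal A(z_j,tr_j),\qquad cr_j^{1+C\delta}\le\ell_j\le Cr_j^{1-C\delta}.
\]
Put $\omega_j^2=\int_{B_1}|\sigma_j|^2$. Then $\omega_j^2\ge r_j^{1/4+C\delta}$ for large $j$, and hypothesis (i) of Proposition~\ref{blowup} follows from the choice of $r_j$. Since $\tr\sigma$ lies in every $L^m$, we have $\int_{B_t}|\tr\sigma_j|^2\le C_tr_j^{2-C\delta}$, which gives (ii). Hypothesis (iii) holds by scale invariance, since $\lambda(M,\gamma)\ge\Lambda$. The conclusion of the proposition contradicts the definition of $\omega_j$. This proves \eqref{decay}.

By \eqref{sigma}, \eqref{JN} and \eqref{decay}, $\fint_{B_r(z)}|\partial_y(\gamma^{-1}\circ F)|\le Cr^{-1+\frac18-C\delta}$. Morrey's lemma shows that $\gamma^{-1}\circ F$ is continuous. As $\det\gamma=1$, it follows that $\gamma$ is a continuous Riemannian metric. By \eqref{distortion}, the ball of radius $t$ about $F(z)$ lies in $F(B_r(z))$ for $r=Ct^{1-\delta}$. So \eqref{decay} bounds the integral of $|\partial\gamma|^2$ over this ball by $Ct^{\,n-2+\frac18}$.
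\end{proof}

The next two subsections prove the following rigidity statement.

\begin{theorem}\label{rigid}
Let $\gamma$ be a metric of Morrey class on $M$ with $\lambda(M,\gamma)\ge\Lambda$, and let $o\in M$. Then there is a conformal diffeomorphism $\Phi_0:(M\setminus\{o\},\gamma)\to\nR^n$ of class $C^1\cap W^{2,2}_{loc}$.
\end{theorem}

\subsection{Decompactification}

Choose smooth coordinates $z$ centered at $o$ with $\gamma(o)=I$. The inverted coordinates $y=z/|z|^2$ describe the end of $\hat M=M\setminus\{o\}$. Let $\mathcal X$ be the space of functions $h\in L^{2n/\alpha}(\nR^n)$ with
\[
\sup_{B_r\subset\nR^n}r^{2-n-2\alpha}\int_{B_r}|\partial h|^2<\infty,
\]
with the natural norm. Its elements are bounded, H\"older continuous, and tend to zero at infinity. It is a Banach algebra. Smooth Fourier multipliers of degree zero are bounded on $\mathcal X$, because they are bounded on Lebesgue and Morrey spaces \cite{Pe}.

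\begin{lemma}\label{end}
There are a metric $\hat\gamma$ of Morrey class on $\hat M$ and a unimodular metric $\gamma_\infty$ on $\nR^n$ with these properties:
\begin{enumerate}
\item[(i)] $\hat\gamma$ is conformal to $\gamma$ by a $C^1\cap W^{2,2}_{loc}$ diffeomorphism of $\hat M$;
\item[(ii)] $\hat\gamma=\gamma_\infty$ on the end, outside a compact set;
\item[(iii)] $\gamma_\infty-I\in\mathcal X$, $\partial_b\gamma_\infty^{ab}=0$ and $\int_{\nR^n}|\partial\gamma_\infty|^2<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: The gauge at infinity.} In the coordinates $y$, the metric $g_1=|y|^4\gamma$ equals $I+\mathsf O(\gamma(z)-I)\mathsf O$, where $\mathsf O=I-2|y|^{-2}y\otimes y$. Hence $g_1-I=O(|y|^{-\alpha})$, and
\[
r^{2-n}\int_{B_r(y)}|\partial g_1|^2\le Cr^{2\alpha}|y|^{-4\alpha}\qquad(r\le|y|/2).
\]
Summing over dyadic shells handles the remaining balls. It follows that $g_2=I+(1-\chi(y/T))(g_1-I)$ satisfies $\|g_2-I\|_{\mathcal X}\to0$ as $T\to\infty$.

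We solve \eqref{system} on $\nR^n$ for $g'=g_2$, with zero right side and $F=y+\xi$. The equation has the form $\LL\xi=\dv\mathcal R(\hat g_2-I,D\xi)$, where $\mathcal R$ is analytic and $\mathcal R(h,P)=O(|h|+|P|^2)$. The operator $D\LL^{-1}\dv$ is a multiplier of degree zero. For large $T$, the contraction principle gives a solution with $\xi(0)=0$ and $D\xi$ as small as we like in $\mathcal X$. Then $F$ is a bi-Lipschitz diffeomorphism.

The unimodular metric $\gamma_\infty$ conformal to $F_*g_2$ has $\partial_b\gamma_\infty^{ab}=0$, and $\gamma_\infty-I$ is small in $\mathcal X$. The map $y+(1-\chi(y/2T))\xi$ extends by the identity to a diffeomorphism of $\hat M$. Pushing $\gamma$ forward and multiplying by a conformal factor of Morrey class produces $\hat\gamma$. By invariance,
\begin{equation}\label{sob}
E_{\hat\gamma}(w)\ge\Lambda\|w\|_{2^*}^2\qquad\text{for all }w\in C_c^\infty(\hat M).
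\end{equation}

\emph{Step 2: Finite energy.} Put $\mathcal A(t)=\int_{B_t}|\partial\gamma_\infty^{-1}|^2_{\gamma_\infty}$, and suppose that $\mathcal A(t)\to\infty$. Since $\mathcal A(t)\le Ct^{n-2+2\alpha}$ and $2\alpha<\frac14$, the function $\mathcal A(t)t^{-(n-2+1/4)}$ attains its maximum over $[j,\infty)$ at some $t_j$. Let
\[
\gamma_j(x)=\gamma_\infty(t_jx),\qquad\omega_j^2=t_j^{2-n}\mathcal A(t_j).
\]
Then $(\mathrm{id},\gamma_j^{-1/2})$ is a tame parametrization of $\gamma_j$ over any ball, and $\gamma_j\to I$ away from the origin. Hypotheses (i) and (ii) of Proposition~\ref{blowup} hold if $T_j$ is chosen large enough.

To check (iii), let $v_j$ be bounded in $C^1$. Multiply it by $1-\chi(t_jx/T')$, where $\hat\gamma=\gamma_\infty$ outside $B_{T'}$. The product satisfies the rescaled form of \eqref{sob}. This cutoff changes $E_{\gamma_j}(v_j)$ and $\|v_j\|_{2^*}^2$ by $O(t_j^{2-n})$, which is $o(\omega_j^2)$. So the proposition applies, and it contradicts $\int_{B_1}|\sigma_j|^2=\omega_j^2$.
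\end{proof}

\subsection{The positive mass theorem}

We use the positive mass theorem in the following form. It is due to Schoen and Yau for $n\le7$ \cite{SY1}. For all dimensions see \cite{Lo2,SY2} and \cite[Corollary 1.6]{BW}.

\begin{theorem}\label{pmt}
Let $g$ be a smooth scalar-flat metric on $\hat M$ that equals $v^{\frac4{n-2}}I$ near infinity, where $v=1+A|x|^{2-n}+O(|x|^{1-n})$. Then $A\ge0$.
\end{theorem}

The statement in \cite{BW} assumes positive scalar curvature. To reduce to it, change $g$ by the conformal factor $(1+t\phi)^{\frac4{n-2}}$, where $\phi$ tends to zero at infinity and $-\Delta_g\phi$ is positive and equals $|x|^{-n-1/2}$ near infinity. Then let $t\to0$.

\begin{proof}[Proof of Theorem~\ref{rigid}]
\emph{Step 1: A mass functional.} Fix a smooth background metric on $\hat M$ that is Euclidean near infinity. Let $\mathcal D\subset L^{2^*}$ be the completion of $C_c^\infty(\hat M)$ in the norm $\|w\|=\|\nabla w\|_2$.

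Let $\mu$ be a measure of total mass $m_0$ with $\mu(B_r)\le C_0r^{n-2+2\alpha}$ for $r\le1$. In a chart, its Newtonian potential is at most
\[
C\int_0^1\min\{m_0,C_0r^{n-2+2\alpha}\}\,r^{1-n}dr+Cm_0 .
\]
By Schur's test,
\begin{equation}\label{form}
\int w^2d\mu\le c(m_0,C_0)\|w\|^2,\qquad\text{where }c(m_0,C_0)\to0\text{ as }m_0\to0 .
\end{equation}

Consider continuous metrics $g'$ on $\hat M$ that tend to $I$ at infinity and for which $|\bar\nabla g'|^2$ is such a measure. By Lemma~\ref{end}, $\hat\gamma$ is one of them. By \eqref{form}, formula \eqref{LLform} defines a bounded quadratic form $E_{g'}$ on $\nR\oplus\mathcal D$. This form varies continuously in norm when $g'$ varies continuously in $C^0$ and $\bar\nabla g'$ in $L^2$, with $C_0$ fixed. Closeness of metrics below refers to this convergence.

Split $|V|^2+|Z|$ for $\hat\gamma$ into a bounded part with compact support and a part of small mass. Then \eqref{form} gives $E_{\hat\gamma}(w)\ge c\|w\|^2-C\|w\|_{2^*}^2$. With \eqref{sob}, this shows that $E_{\hat\gamma}$ is coercive on $\mathcal D$. So for $g'$ near $\hat\gamma$ the infimum
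\[
\mathfrak m(g')=\inf_{w\in\mathcal D}E_{g'}(1+w)
\]
is attained at a unique function, and $\mathfrak m$ is continuous. The minimizer $v=1+w$ is nonnegative, because $|v|$ has the same energy.

\emph{Step 2: $\mathfrak m\le0$ near $\hat\gamma$.} Hardy's inequality gives $(g'-I)/|x|\in L^2$ on the end. By cutting off and mollifying, we can therefore approximate $g'$ by smooth metrics that are Euclidean near infinity. For such a metric the minimizer $v$ is smooth and positive, and $v^{\frac4{n-2}}g'$ is scalar-flat. Near infinity $v$ is harmonic, so $v=1+A|x|^{2-n}+O(|x|^{1-n})$. Integration by parts and Theorem~\ref{pmt} give
\[
\mathfrak m(g')=-a_n(n-2)|\nS^{n-1}|A\le0 .
\]

\emph{Step 3: $\mathfrak m(\hat\gamma)\ge0$.} Put $U_T(x)=U(x/T)$ and $k=\gamma_\infty^{-1}-I$. By \eqref{expand},
\[
E_{\gamma_\infty}(U_T)=\Lambda\|U_T\|_{2^*}^2+\int T^{-2}\Psi(x/T)\tr k+\int\V(S)U_T^2 .
\]
We have $T^{-2}\Psi(x/T)\le C|x|^{-2}$, $|\tr k|\le C|k|^2$ and $k/|x|\in L^2$. By dominated convergence,
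\[
E_{\gamma_\infty}(U_T)-\Lambda\|U_T\|_{2^*}^2\to E_{\gamma_\infty}(1)\qquad\text{as }T\to\infty .
\]

Let $v-1\in C_c^\infty(\hat M)$. Let $\chi_0\in C_c^\infty(\hat M)$ equal $1$ on a compact set outside which $v=1$ and $\hat\gamma=\gamma_\infty$. Put
\[
u_T=v+(1-\chi_0)(U_T-1)\in\mathcal D .
\]
Then $u_T=U_T$ outside a fixed compact set, and $u_T\to v$ in $C^1_{loc}$. Hence
\[
E_{\hat\gamma}(u_T)-E_{\gamma_\infty}(U_T)\to E_{\hat\gamma}(v)-E_{\gamma_\infty}(1).
\]
Also $\|u_T\|_{2^*}^{2^*}=\|U_T\|_{2^*}^{2^*}+O(1)$ and $\|U_T\|_{2^*}^{2^*}=cT^n$, so $\|u_T\|_{2^*}^2=\|U_T\|_{2^*}^2+O(T^{-2})$. Applying \eqref{sob} to $u_T$ and letting $T\to\infty$ gives $E_{\hat\gamma}(v)\ge0$.

\emph{Step 4: Flatness.} Thus $\mathfrak m(\hat\gamma)=0$ is a local maximum of $\mathfrak m$. We conclude with the variational argument of Schoen and Yau.

The minimizer $v_0$ for $\hat\gamma$ solves a linear elliptic equation in divergence form whose lower-order coefficients $|V|^2$ and $|Z|$ satisfy the Morrey bound above. By the Harnack inequality and the H\"older estimate for such equations \cite[Chapter 3]{MZ}, $v_0$ is positive and uniformly H\"older continuous. Since $v_0-1\in L^{2^*}$, it tends to $1$ at infinity.

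Let $h$ be a smooth symmetric tensor with compact support, and put $\dot E=\frac d{dt}\big|_{t=0}E_{\hat\gamma+th}(v_0)$. For $w\in\mathcal D$,
\[
E_{\hat\gamma+th}(v_0+w)=E_{\hat\gamma}(w)+t\dot E+O\bigl(t^2+|t|\,\|w\|+|t|\,\|w\|^2\bigr).
\]
Hence $0\ge\mathfrak m(\hat\gamma+th)\ge t\dot E-Ct^2$ for small $t$ of either sign, and $\dot E=0$.

By conformal invariance and density, $g_*=v_0^{\frac4{n-2}}\hat\gamma$ is a critical point of the Einstein--Hilbert action, in the form \eqref{LLform}, under compactly supported variations in $C^0\cap W^{1,2}$. That is, $\Ric_{g_*}=0$ weakly.

The metric $g_*$ is H\"older continuous and lies in $W^{1,2}_{loc}$. Its harmonic coordinates are therefore of class $C^1\cap W^{2,2}_{loc}$; see \cite[Chapter 3, \S9]{Ta}. In these coordinates $g_*$ is a continuous weak solution of a diagonal elliptic system with quadratic growth in the gradient, so it is smooth \cite{Gi}.

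Now $g_*$ is complete and Ricci-flat. It tends to $I$ at infinity, so its asymptotic volume ratio is one. By the Bishop--Gromov theorem, $(\hat M,g_*)$ is isometric to $\nR^n$. Composing this isometry with the diffeomorphism of Lemma~\ref{end} gives $\Phi_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
If no such $\varepsilon$ exists, there are smooth metrics $g_i\to g$ with $\lambda(M,g_i)\to\Lambda$. By Theorem~\ref{D}, $\lambda(M,\gamma)\ge\Lambda$. Proposition~\ref{holder} and Theorem~\ref{rigid} then provide $\Phi_0$.

The map $\Phi_0\circ F$, followed by inverse stereographic projection, extends to a homeomorphism $\Phi:M\to\nS^n$. Away from one point, $\Phi$ lies in $W^{1,n}_{loc}$ and is conformal almost everywhere. Consequently $\int|d\Phi|^n$ is a multiple of the volume of $\nS^n$. A point is removable for $W^{1,n}$, so $g$ is conformally round.
\end{proof}

\subsection{Existence of Yamabe metrics}

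Aubin's form of the Sobolev inequality \cite[Theorem 2.3]{LP} extends to continuous metrics by comparison with a nearby smooth metric. Thus for each $\nu>0$ there is $C_\nu$ such that
\begin{equation}\label{aubin}
a_n\|\nabla u\|_2^2\ge(\Lambda-\nu)\|u\|_{2^*}^2-C_\nu\|u\|_2^2
\end{equation}
holds for all metrics in a $C^0$ neighborhood of $g$.

\begin{proof}[Proof of Theorem~\ref{A}]
Let $g_i\to g$ with $\R_{g_i}\ge-\kappa$ and $\kappa\ge0$. Then $\lambda(M,g_i)$ is bounded below. Let $(F,\gamma)$ be the gauge of Theorem~\ref{D}, and write $E=E_\gamma$ and $\lambda=\lambda(M,\gamma)>-\infty$.

For Lipschitz $v$ put $\iota v=\rho\,v\circ F$. Norms of $\iota v$ are taken with respect to $g$, so that $\|\iota v\|_{2^*}=\|v\|_{2^*}$. By \eqref{limsup} and weak lower semicontinuity, $\iota v\in W^{1,2}(M)$ and
\begin{equation}\label{lower}
E(v)\ge a_n\|\nabla\iota v\|_2^2-\kappa\|\iota v\|_2^2 .
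\end{equation}
In particular $\rho=\iota1\in W^{1,2}(M)$.

\emph{Step 1: A convergent minimizing sequence.} Suppose first that $\lambda<\Lambda$. Let $v_k\ge0$ be a Lipschitz minimizing sequence with $\|v_k\|_{2^*}=1$. Let $\mathcal H$ be the completion of the Lipschitz functions for the quadratic form $E(v)+(\kappa+1)\|\iota v\|_2^2$. Both $E$ and $\iota:\mathcal H\to W^{1,2}(M)$ extend continuously.

Along a subsequence, $v_k\rightharpoonup\mathbf v$ in $\mathcal H$, and $u_k=\iota v_k$ converges to $u=\iota\mathbf v$ in $L^2$ and almost everywhere. Put $b=\|u\|_{2^*}^{2^*}\in[0,1]$. The Brezis--Lieb lemma \cite{BL} gives $\|u_k-u\|_{2^*}^{2^*}\to1-b$. By \eqref{lower} and \eqref{aubin},
\[
\lambda=E(\mathbf v)+\lim_kE(v_k-\mathbf v)\ge\lambda\,b^{2/2^*}+\Lambda(1-b)^{2/2^*}.
\]
Since $\Lambda>\max\{\lambda,0\}$, this forces $b=1$. Hence $v_k$ converges in $L^{2^*}$.

Suppose now that $\lambda\ge\Lambda$. By Proposition~\ref{holder} and Theorem~\ref{rigid}, $\Phi_0^*I=w^{\frac4{n-2}}\gamma$ with $w\in C^0\cap W^{1,2}_{loc}(\hat M)$. The functions $w\cdot(\chi(\cdot/k)U)\circ\Phi_0$ converge in $L^{2^*}$, and their Yamabe quotients tend to $\Lambda$. So $\lambda=\Lambda$, and mollifying and normalizing gives a sequence $v_k$ as before.

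In both cases let $v$ be the limit of $v_k$. We may assume convergence almost everywhere. The parallelogram law gives
\[
E(v_k-v_l)\le2E(v_k)+2E(v_l)-\lambda\|v_k+v_l\|_{2^*}^2\to0 .
\]
By \eqref{lower}, $u_k=\iota v_k$ converges in $W^{1,2}(M)$ to $u=\rho\,v\circ F$.

\emph{Step 2: The equation.} Let $\phi_k$ be Lipschitz, with $E(\phi_k)$ and $\|\phi_k\|_{2^*}$ bounded. Expand the inequality $E(v_k+t\phi_k)\ge\lambda\|v_k+t\phi_k\|_{2^*}^2$, and let $k\to\infty$ and then $t\to0$. Writing $E$ also for the bilinear form, we get
\begin{equation}\label{EL}
E(v_k,\phi_k)-\lambda\int v_k^{2^*-1}\phi_k\,d\mu_\gamma\to0 .
\end{equation}

Fix $0<t\le1$. The identity
\[
\rho\,\nabla\bigl(\log(v_k+t)\circ F\bigr)=\frac{\nabla u_k-(v_k\circ F)\nabla\rho}{v_k\circ F+t}
\]
and dominated convergence show that its left side converges in $L^2(g)$. Equivalently, $\nabla\log(v_k+t)$ converges in $L^2(\gamma)$. The limit is $\nabla\ell_t$, where $\ell_t=\log(v+t)$.

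So for smooth $\zeta$, the functions $\phi_k=\zeta/(v_k+t)$ are admissible in \eqref{EL}. Since $\R_\gamma\in L^1$, we obtain
\begin{equation}\label{riccati}
\int\Bigl(a_n\langle\nabla\ell_t,\nabla\zeta\rangle_\gamma-a_n|\nabla\ell_t|_\gamma^2\,\zeta+\R_\gamma\frac v{v+t}\,\zeta\Bigr)d\mu_\gamma=\lambda\int\frac{v^{2^*-1}}{v+t}\,\zeta\,d\mu_\gamma .
\end{equation}
Taking $\zeta=1$ bounds $\int|\nabla\ell_t|_\gamma^2$ independently of $t$. As $v\not\equiv0$, the functions $\ell_t$ are uniformly bounded on a set of positive measure. The Poincar\'e inequality then bounds them in $W^{1,1}(M)$. Hence $v>0$ almost everywhere and $\log v\in L^1$.

By monotone convergence, $\nabla\ell_t=\frac{v+1}{v+t}\nabla\ell_1$ converges in $L^2(\gamma)$ as $t\to0$, and the limit is $\nabla\log v$. Letting $t\to0$ in \eqref{riccati} gives \eqref{csc}.

Finally, on an open set where $g$ is smooth, $F$ and $\rho$ are smooth. Take $\phi_k$ in \eqref{EL} to be a fixed smooth function supported in the image of that set. Then $u$ is a $W^{1,2}$ weak solution of $-a_n\Delta_gu+\R_gu=\lambda u^{2^*-1}$ there. It is smooth and positive by \cite{Tr} and the maximum principle.
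\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor}]
By Theorem~\ref{B} we may assume that $\lambda(M,g')\le\Lambda'$ for a fixed $\Lambda'\in(0,\Lambda)$. Then $-a_n\Delta_{g'}u\le\Lambda'u^{2^*-1}+\kappa u$. Testing with $u^{1+2\beta}$, $\beta\ge0$, and using H\"older's inequality gives
\[
a_n\frac{1+2\beta}{(1+\beta)^2}\|\nabla u^{1+\beta}\|_2^2\le\Lambda'\|u^{1+\beta}\|_{2^*}^2+\kappa\|u^{1+\beta}\|_2^2 .
\]
For $\beta=0$ this is the $W^{1,2}$ bound. For small $\beta>0$, \eqref{aubin} bounds $u$ in $L^{2^*(1+\beta)}$. So $u^{2^*-2}$ is bounded in $L^{(1+\beta)n/2}$, and Moser iteration bounds $u$ in $L^\infty$.
\end{proof}

\end{document}
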